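\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{enumitem}
\setlist{itemsep=3pt,topsep=5pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\|#1\|_{\mathrm{fl}}}
\title[The Lov\'asz conjecture for large girth]{The Lov\'asz conjecture for graphs of large girth\\ and degree at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
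\begin{abstract}
Lov\'asz asked in 1969 whether all connected vertex-transitive graphs have Hamiltonian paths. Li and Methuku recently found cycles of length \(n^{1-o(1)}\) in all such graphs of order \(n\), and Ma and Zhao found cycles of linear length.

We prove that for every \(d\ge4\) there is a constant \(g(d)\) such that every connected vertex-transitive graph of degree \(d\) and girth at least \(g(d)\) has a Hamiltonian cycle. Nothing is assumed about the order, the diameter, the expansion or the automorphism group. The proof builds an absorber with linearly many terminals, by an induction that descends from the first scale of polynomial growth. We then use the Lov\'asz local lemma to find a 2-factor all of whose cycles meet the absorber. The role usually played by expansion is taken by a spectral estimate valid in all vertex-transitive graphs, together with a higher-rank Kadison--Singer theorem.
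\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
A graph is \emph{vertex-transitive} if its automorphism group is transitive on its vertices. Lov\'asz~\cite{Lovasz} asked in 1969 whether this symmetry forces a connected graph to have a \emph{Hamiltonian path}, that is, a path through all its vertices. Only four connected vertex-transitive graphs on at least three vertices are known to have no Hamiltonian cycle, and a conjecture attributed to Thomassen says that there are finitely many. All graphs in this paper are finite.

One line of work looks for long cycles in an arbitrary connected vertex-transitive graph of order \(n\). Babai's bound \(\Omega(\sqrt n)\)~\cite{Babai} was improved by DeVos~\cite{DeVos} and then in several further steps, reaching \(n^{2/3-o(1)}\) in the work of Buci\'c, Christoph, Pokrovskiy and Steiner~\cite{BCPS}. Li and Methuku~\cite{LM} proved the bound \(n^{1-o(1)}\), which was obtained independently by the authors of~\cite{BCPS}. The strongest general result is the following.

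\begin{theorem}[Ma and Zhao~\cite{MZ}]
Every connected vertex-transitive graph on \(n\ge3\) vertices has a cycle of length \(\Omega(n)\). If its degree \(d\) is sufficiently large, it has a cycle of length at least \((1-d^{-1/100})n\).
\end{theorem}

A second line proves Hamiltonicity under additional hypotheses. These may be algebraic, as in Witte's theorem on Cayley graphs of prime-power order~\cite{Witte} and its extension to vertex-transitive graphs by Maghsoudi, Maru\v si\v c and Miraftab~\cite{MMM}. They may also concern the degree. Christofides, Hladk\'y and M\'ath\'e~\cite{CHM} settled the case of linear degree, and Bedert, Dragani\'c, M\"uyesser and Pavez-Sign\'e~\cite{BDMP} treated Cayley graphs of degree at least \(n^{1-\delta}\). The theorems of Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS} and of Brada\v c and Janzer~\cite{BJ} reach sparser graphs, but need both expansion and large degree.

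We prove the conjecture in every fixed degree \(d\ge4\) under a single local hypothesis: there is no cycle shorter than a constant.

\begin{theorem}\label{thm:main}
For every \(d\ge4\) there is \(g(d)\) such that every connected vertex-transitive graph of degree \(d\) and girth at least \(g(d)\) has a Hamiltonian cycle.
\end{theorem}

The constant \(g(d)\) does not depend on the order. For a Cayley graph, the hypothesis excludes a fixed finite list of relations among the generators, and the group is otherwise arbitrary. The graph may be an expander, or it may have diameter linear in its order. Theorem~\ref{thm:main} does not settle the whole conjecture: graphs with short cycles and cubic graphs remain open. The proof needs a fourth edge at certain vertices.

Several ingredients come from earlier work. Our basic switching gadget is a variant of the comparator used in~\cite{DMMPS}, and our induction is in the spirit of iterative absorption~\cite{KKO}. The use of the theorem of Marcus, Spielman and Srivastava~\cite{MSS} to control all cuts at once is familiar from thin trees~\cite{HO}; we need a higher-rank version due to Kathuria~\cite{Kathuria}. We also use the spectral embedding argument of Lyons and Oveis Gharan~\cite{LOG} and the entropy method of Benjamini, Duminil-Copin, Kozma and Yadin~\cite{BDKY}. Random short paths whose congestion is bounded by symmetry appear in~\cite{LM}.

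\subsection{Structure of the paper}
After an overview in Section~\ref{sec:overview} and preliminaries in Section~\ref{sec:prelim}, we introduce absorbers, frames and layouts in Section~\ref{sec:objects}. Layouts are constructed in Section~\ref{sec:layouts} and absorbers in Section~\ref{sec:absorbers}. The proof of Theorem~\ref{thm:main} is completed in Section~\ref{sec:assembly}.

\section{Proof overview}\label{sec:overview}
Let \(X\) be a graph as in Theorem~\ref{thm:main}. An \emph{absorber} is a subgraph with distinguished terminals that can merge into one all the cycles of a 2-factor passing through it. We find an absorber, and then a 2-factor all of whose cycles pass through it.

\subsection{Multiplying terminals}
Absorbers contain cycles, so they cannot be found at scales where \(X\) looks like a tree. They can be built directly at the first scale where \(X\) has polynomial growth. That scale may be far larger than the girth, and the terminals are then very sparse. We increase their density step by step.

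One step uses many disjoint \emph{networks}, arranged in a fixed order. A network is a bipartite subgraph with many perfect matchings, and each of its vertices also carries a forced path. The forced paths lead from one side of a network to the opposite side of a later one. Thus no choice of perfect matchings closes a cycle. The resulting long paths are few, and they end at the terminals of an absorber that has already been built. In each network there are many edges that can be omitted from the matching independently of one another. Their ends are the terminals of a new absorber, and there are many more of these than before.

\subsection{Routing without expansion}
To build the networks and forced paths, we need many disjoint sparse minors of \(X\), each taking its proportional share of every cut. We call them \emph{zones}. In a vertex-transitive graph of large girth, the low eigenfunctions of the Laplacian have negligible energy on any single edge. This allows us to select zones by a Kadison--Singer theorem, with no loss depending on the order of \(X\). Exact linkages in a zone then follow from the integrality of flows.

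\subsection{Steering a 2-factor}
The whole construction takes a small share of every large-scale cut, so it extends to a 2-factor \(F\). We then force a sparse random family of short paths leading to the absorber. Each of them disturbs the degrees of some nearby vertices. These defects are moved along alternating paths to one further network, where they cancel. A long path of the new 2-factor has many independent chances to enter a forced path, and the local lemma finishes the proof.

\section{Notation and preliminaries}\label{sec:prelim}
\subsection{Graph notation and constants}
Fix \(d\ge4\), and let \(X\) be connected, \(d\)-regular and vertex-transitive, with girth \(g\). Put \(B=X\) if \(X\) is bipartite, and otherwise let \(B\) be its bipartite double cover. Then \(B\) is connected and vertex-transitive, with girth at least \(g\). Its sides are called \(+\) and \(-\). When we say that subsets of \(B\) meet, avoid each other or are far apart, we mean their images in \(X\). We write \(\partial S\) for the set of edges leaving a vertex set \(S\).

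We choose \(b,c,\eta,\eps>0\) in this order, each sufficiently small in terms of \(d\) and its predecessors. Next we choose \(A\) sufficiently large, put \(M=1000A\), and choose \(\omega\) with \(\eps\omega\ge10A/c+10M\). The letter \(C\) denotes constants depending only on these choices, and \(x\asymp y\) means \(y/C\le x\le Cy\). Finally \(K_0\) is sufficiently large, and \(g\) is sufficiently large in terms of all other constants. Always \(K\ge K_0\), and \(o(1)\) refers to \(K\to\infty\).

Fix \(s_0\) with \(3^s\ge s^{3\omega}\) for \(s\ge s_0\). Let \(r_*\) be the largest integer such that balls of radius \(s\) in \(B\) have at least \(s^{3\omega}\) vertices for all integers \(s_0\le s\le r_*\). Then \(r_*\ge g/2-1\).

\subsection{Energy and flux}
The \emph{energy} of a function on \(V(B)\) is \(\cE(f)=\sum_{uv}(f(u)-f(v))^2\), summed over edges. In an auxiliary graph of degree about \(K\), we divide this sum by \(K\). Inequalities between quadratic forms are meant for all \(f\), and inequalities between measures are pointwise. The \emph{flux} of a signed measure \(x\) is the least number \(\fl x\) such that \(|x(S)|\le\fl x\,\cE(1_S)\) for all vertex sets \(S\).

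For probability measures \(\mu,\mu'\), let \(\cD(\mu,\mu')\) be the form \(\E(f(z)-f(z'))^2\), where \(z\sim\mu\) and \(z'\sim\mu'\) are independent. We constantly use
\[
 \cD(\mu,\mu'')\le2\cD(\mu,\mu')+2\cD(\mu',\mu''),\qquad
 |\mu(S)-\mu'(S)|\le\cD(\mu,\mu')(1_S).
\]
A family of pairs \((\mu_i,\mu_i')\) with weights \(a_i\ge0\), by default equal to one, is \emph{\(\sigma\)-light} if
\[
 \sum_ia_i(\mu_i+\mu_i')\le\sigma\qquad\text{and}\qquad\sum_ia_i\cD(\mu_i,\mu_i')\le\sigma\cE.
\]
In this case \(\fl{\sum_ic_i(\mu_i-\mu_i')}\le\sigma\) whenever \(|c_i|\le a_i\).

\subsection{A spectral estimate}
Let \(\Pi_\lambda\) be the projection onto the Laplacian eigenfunctions of \(B\) with eigenvalue at most \(\lambda\). Let \(\varphi(\lambda)\) be its rank divided by \(|V(B)|\).

\begin{lemma}\label{lem:spectral}
If \(h=\Pi_\lambda f\), then for every edge \(uv\),
\[
 \|f-h\|_2^2\le\cE(f)/\lambda,\qquad\|h\|_\infty^2\le\varphi(\lambda)\|f\|_2^2,\qquad(h(u)-h(v))^2\le2\varphi(\lambda)\cE(h).
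\]
We have \(\varphi(1/s)\le s^{-\omega}\) for \(K_0^\eps\le s\le r_*\). There is also \(\lambda_0=\lambda_0(d)>0\) such that \(\varphi(\lambda_0)\to0\) as \(g\to\infty\).
\end{lemma}
\begin{proof}
The first inequality is immediate. The second holds because the diagonal of \(\Pi_\lambda\) is constant. For the third, take an \(\cE\)-orthonormal basis \((h_i)\) of the range of \(\Pi_\lambda\) modulo constants. The quantity \(\sum_i(h_i(u)-h_i(v))^2\) is constant on edge orbits, and its sum over all edges is at most \(\varphi(\lambda)|V(B)|\). Every edge orbit has at least \(|V(B)|/2\) edges, so Cauchy--Schwarz applies.

It follows that \(\|\Pi_\lambda(\delta_u-\delta_v)\|_2^2\le2\lambda\varphi(\lambda)\) on edges. Hence \(\Pi_\lambda(u,v)\ge\varphi(\lambda)/2\) on the ball of radius \((8\lambda)^{-1/2}\) about \(u\). As \(\sum_v\Pi_\lambda(u,v)^2=\varphi(\lambda)\), this ball has at most \(4/\varphi(\lambda)\) vertices, which bounds \(\varphi(1/s)\). Finally, the lazy walk on the \(d\)-regular tree has return probabilities at most \(\theta^t\) for some \(\theta<1\). Thus \((1-\lambda/(2d))^t\varphi(\lambda)\le\theta^t\) for \(t<g\).
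\end{proof}

A set \(S\subseteq V(B)\) is \emph{\(\sigma\)-thin} if the edges meeting \(S\) contribute at most \(\sigma\cE(h)\) to \(\cE(h)\) for every \(h\) in the range of \(\Pi_{\lambda_0}\).

\subsection{Selecting disjoint objects}
\begin{theorem}[Kathuria~\cite{Kathuria}]\label{thm:KS}
Let \(Q_1,\ldots,Q_m\) be positive semidefinite matrices with sum \(I\), each of norm at most \(\delta\) and rank at most \(R\). There are signs such that \(\|\sum_j\pm Q_j\|=O(\sqrt\delta\log(2R))\), with an absolute implied constant.
\end{theorem}

Consider a finite set of \emph{items} \(j\) with weights \(w_j\ge0\). Each item uses between \(1\) and \(\ell\) \emph{resources}, and the \emph{load} of a resource is the total weight of the items using it. A \emph{test} consists of positive semidefinite forms \(Q_j\), one per item, and a \emph{reference} form \(Q\). These forms may be scalars. The \emph{mean} of the test is \(\sum_jw_jQ_j\). Suppose that, for each item, the ranks of its forms over all tests sum to at most \(R\). Put \(L=C_1\log(3\ell R)\), with \(C_1\) a large absolute constant. A test is
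\begin{itemize}
\item \emph{fine} if its mean is at most \(Q\) and every \(Q_j\le(\ell L)^{-20}Q\);
\item \emph{coarse} if its mean is at most \(Q/(\ell L^4)\) and every \(Q_j\le Q/L^3\).
\end{itemize}

\begin{lemma}[Selection]\label{lem:select}
If all loads are at most \(1/(C_1\ell)\), there is a set \(S\) of items, no two sharing a resource, such that \(\sum_{j\in S}Q_j\) is within \(Q/100\) of its mean for every fine test, and is at most \(Q\) for every coarse test.
\end{lemma}
\begin{proof}
Suppose that \(\sum Q_j\le I\) in Theorem~\ref{thm:KS}. Add small rank-one matrices with sum \(\delta^{1/3}I\), and conjugate so that the total is \(I\). This gives signs with error \(O(\delta^{1/3}\log(2R))\). Now let \(\sum w_jQ_j\le I\), and round the binary digits of the weights one position at a time. The errors form a geometric series. So the weights can be rounded to integers with error \(O(\delta^{1/3}\log(2R))\), provided this is small. We apply this to direct sums of tests, each normalized by its reference.

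Multiply the weights by \(\Lambda=C_1\ell L^3/2\), divide the forms of the fine tests by \(\Lambda\), and add a scalar test with reference \(L^3\) for each resource. Rounding gives a multiset \(S_0\) that uses every resource at most \(L^3\) times and passes the coarse tests. In each fine test, \(\Lambda^{-1}\sum_{S_0}Q_j\) is within \(Q/400\) of the mean.

Partition \(S_0\) into \(\ell L^3+1\) classes, none containing two items that share a resource. Treat the classes in turn. Discard the items that share a resource with an item already selected. Give the others weight \(1/\Lambda\) and round, using for each fine test both \(Q_j\) and \(N_j=\Lambda^{-1}\sum_iQ_i\), where \(i\) runs over the items of \(S_0\) sharing a resource with \(j\). The errors over all classes sum to at most \(Q/400\). The discarded items satisfy
\[
 \Lambda^{-1}\sum_{i\text{ discarded}}Q_i\le\sum_{j\in S}N_j\le\Lambda^{-1}\sum_{j\in S_0}N_j+\frac Q{400}\le\Bigl(\frac4{C_1}+\frac1{400}\Bigr)Q.\qedhere
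\]
\end{proof}

When the items are subsets of \(B\) of size bounded independently of \(g\), Lemma~\ref{lem:spectral} makes thinness a fine test. Thus, if every vertex lies in items of total weight at most \(\sigma\), where \(\sigma>0\) is independent of \(g\), we may require the selected union to be \(3\sigma\)-thin.

\subsection{Sparse targets for non-backtracking walks}
The next lemma is used twice. Fix \(\theta<1\) and \(C_2\). Let \(\rho\) be large but independent of \(g\), and let \(\rho\ll a\ll\log(1/\gamma)\ll k\le\rho^2\), where each \(\ll\) stands for a sufficiently large constant factor. Consider one or two Markov chains, possibly killed, with at most \(d\) states located at each vertex of \(B\). Their trajectories are non-backtracking walks, and their \(j\)-step transition probabilities are at most \(C_2\theta^j\).

We are given weighted subtrees of \(B\) of diameter at most \(\rho\), of total weight at most \(\gamma d^{3\rho}\) through each vertex. We are also given at most \(d^\rho\) \emph{markings}. A marking assigns to some of the trees a state located in the tree, so that every state of one chain is marked with total weight \(\gamma\).

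\begin{lemma}\label{lem:targets}
We can select trees at mutual distance at least \(3a\) so that the following hold for every initial state \(x\) and every marking of its chain. Call a selected tree \emph{distant} if its distance from \(x\) is at least \(a\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item The chain meets a distant tree within \(k+1\) steps with probability at most \(d^{-10\rho}\).
\item For \(k/2\le j\le k+1\), it is at a selected mark at time \(j\) with probability at most \(2\gamma\).
\item Let \(j\in\{k,k+1\}\). If the chain survives to time \(j\) with probability at least \(1/2\), then with probability at least \(\gamma/3\) it is then at the mark of a selected tree and has met no other distant tree.
\end{enumerate}
We may also impose fine tests with \(Q_j\le\gamma Q\) and total rank \(d^{O(k)}\) per tree.
\end{lemma}
\begin{proof}
A tree uses as resources the vertices within distance \(2a\) of it. One distant tree is met with probability \(O(d^\rho\theta^a)\), so (i) is a coarse test. For \(j\ge k/2\), we use fine tests for the probability of being at a selected mark, and for that of being in a selected tree. This gives (ii), and bounds the latter probability by \(4\gamma d^{3\rho}\). In (iii), the chain is at a selected mark with probability at least \(0.49\gamma\). By the Markov property, trajectories that also meet another distant tree by time \(k/2\) contribute at most \(d^{-10\rho}\cdot2\gamma\). Those meeting one later contribute at most \(k\cdot4\gamma d^{3\rho}\cdot d^{-10\rho}\).
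\end{proof}

\section{Absorbers, frames and layouts}\label{sec:objects}
\subsection{Absorbers}
\begin{definition}
An \emph{absorber} consists of a vertex set, a nonempty subset of \emph{terminals}, and a family of subgraphs on this vertex set, called \emph{states}. In each state the terminals have degree one and all other vertices have degree two. For every pairing of the terminals, some state must become a single cycle when the pairs are added as new edges. A path that lies in every state is \emph{forced}.
\end{definition}

Extending a terminal by a forced path gives an absorber. So does joining terminals of two disjoint absorbers by a forced path. Indeed, fix any state of the second, and choose a state that puts the first on a single cycle. That cycle passes through the second absorber, whose state we then choose again.

A \emph{switch} consists of an even cycle \(v_0v_1\ldots v_{2m-1}\) and disjoint forced paths joining \(v_i\) to \(v_{-i}\) for \(2\le i<m\). Its terminals are \(v_0,v_1,v_{-1},v_m\). Each perfect matching of the cycle gives a state consisting of two paths. In one state \(v_0\) is joined to \(v_1\), and in the other to \(v_{-1}\). Two different pairings of four points form a single cycle, so a switch is an absorber.

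\subsection{Models and frames}
A \emph{model} of a bipartite graph \(\Gamma\) assigns to each vertex \(v\) a connected subgraph \(T_v\) of \(B\), its \emph{body}, with a \emph{root} on the side of \(v\). It assigns to each edge \(uv\) a path \(P_{uv}\) between the roots, with all its vertices in \(T_u\cup T_v\). We require the following.
\begin{itemize}
\item Two of these paths meet only in a common initial segment of even length from a common root. Each path has ten consecutive vertices on no other path.
\item Every vertex of these paths is the \emph{base} of a \emph{foot}, a connected subgraph joined to it by an edge. All bodies and feet are disjoint.
\end{itemize}
The \emph{feet at \(v\)} are those based on the paths \(P_{uv}\).

Matchings lift to models. Given a subgraph of \(\Gamma\), take the second, fourth, \ldots\ edge of each of its paths. This matching covers every vertex of those paths except the roots. Given a matching of the subgraph, exchange edges along the corresponding paths. Then only the roots of unmatched vertices remain uncovered.

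\begin{definition}
A \emph{frame of degree \(K\)} is a bipartite graph \(\Gamma\) with a model. Each foot \(\tau\) has a set \(N(\tau)\) of between \(K^{b/2}\) and \(K^b\) vertices of \(\Gamma\), to whose bodies it is adjacent. Write \(\nu_\tau\) for the uniform measure on \(N(\tau)\), and \(P_0\) for the simple random walk on \(\Gamma\). We require the following, where \(C_0\ge3\) depends only on \(d\).
\begin{enumerate}[label=(F\arabic*)]
\item All degrees lie in \([K/C_0,C_0K]\). Each path has at most \(K^\eta\) vertices. Bodies and feet have diameter at most \(K^\eta\) in \(B\).
\item For each vertex \(v\), the feet at \(v\) satisfy \(\sum\nu_\tau\le K^{-b/2}\) and \(\sum\nu_\tau P_0\le K^{-1/2}\).
\item The pairs \((\delta_u,\nu_\tau)\), one for each ordered edge \(uv\) and foot \(\tau\) on \(P_{uv}\), are \(K^{1+\eta}\)-light.
\item For \(K^\eps\le s\le r_*\) and every \(f\), there is \(h\) with \(\|f-h\|_2^2\le K^\eps s\,\cE(f)\) and
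\[
 \|h\|_\infty^2\le K^{10A/c}s^{-\omega}\|f\|_2^2,\qquad(h(u)-h(v))^2\le K^{10A/c}s^{-\omega}\dist(u,v)^2\cE(f).
\]
\end{enumerate}
Here and below, distances in a frame are measured in \(B\) between roots.
\end{definition}

We only use frames with \(K\le r_*^{1+c}\). By Lemma~\ref{lem:spectral}, \(B\) itself satisfies (F4) with \(K=K_0\). Take \(s=K^\eps\) in (F4). For probability measures \(\mu,\mu'\le\sigma\) supported in a common set of diameter at most \(K\), we get
\begin{equation}\label{eq:spread}
 \cD(\mu,\mu')\le C(\sigma K^{2\eps}+K^{-M})\cE.
\end{equation}
Expanding \(\langle f,(f-h)+h\rangle\) also gives \(\|f\|_2\le K^\eps\cE(f)^{1/2}+K^{-M}\|f\|_1\). Let \(P\) be the lazy walk on a frame. By this inequality, the squared norm of the density of \(\delta_vP^t\) with respect to the degrees drops by a factor \(1-K^{-2\eps}/C\) at each step until it is negligible. Hence
\begin{equation}\label{eq:heat}
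 P^t(u,v)\le K^{-M}\qquad(t\ge K^{3\eps}).
\end{equation}

\subsection{Layouts}
Let \(Y\) be a frame of degree \(K\), or let \(Y=B\) and \(K=K_0\). We will divide \(Y\) into many sparse copies of itself, according to a \emph{plan}.

A plan lists at most \(K^{30A}\) \emph{classes} \(Z\), with densities \(\gamma_Z\ge K^{-30A}\) of sum at most \(3K^{-A}\). Some classes are \emph{zones}. One zone, of density \(K^{-3A}\), is the \emph{child}. The plan may ask for the hubs or the feet of a class, defined below, to be \emph{attached} to certain zones other than the child. The classes attached to a zone \(Z\) must have total density at most \(K^{1-A}\gamma_Z\). The feet of the child are also attached to the child. Each hub is attached to at most \(K^{1/2}\) zones, and each foot to at most three.

\begin{definition}
A \emph{layout} for a plan is a model of a bipartite graph, whose vertices are called \emph{hubs} and are partitioned into the classes. If \(Y\) is a frame, its bodies and feet are unions of those of \(Y\). There are three kinds of edges:
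\begin{itemize}
\item \emph{twin edges}, which form a perfect matching of each class;
\item the edges of each zone;
\item edges from each hub to each zone to which it is attached.
\end{itemize}
An edge \emph{belongs} to its class in the first two cases, and to the zone in the third. The feet of a class are those on its edges. A foot attached to a zone is adjacent to the bodies of some of its hubs. For a hub or foot \(\tau\) attached to \(Z\), let \(\nu^Z_\tau\) be uniform on its neighbours in \(Z\).

There are also a set \(U\subseteq V(Y)\) and, for every hub or foot \(\tau\), a probability measure \(\mu_\tau\) on \(V(Y)\setminus U\). We require the following.
\begin{enumerate}[label=(L\arabic*)]
\item For each class \(Z\) and each side, the hubs of \(Z\) on that side satisfy \(\sum\mu_\alpha\asymp\gamma_Z\) on \(V(Y)\setminus U\).
\item The pairs \((\mu_\alpha,\mu_\tau)\), one for each edge belonging to \(Z\), end \(\alpha\) of it and foot \(\tau\) on it, are \(K^3\gamma_Z\)-light.
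\item Each zone \(Z\) other than the child has maximum degree at most \(\Delta=\lceil C_0K^{1/3}\rceil\), and \(\sum_\tau\nu^Z_\tau=o(1)\). If \(|a_\tau|\le1\) and \(\fl{\sum a_\tau\mu_\tau}\le\gamma_Z/K\), where \(\tau\) runs over objects attached to \(Z\), then \(\sum a_\tau\nu^Z_\tau\) is the divergence of a flow in \(Z\) of size \(o(1/\Delta)\) on each edge.
\item The child, without its twin edges, is a frame of degree \(K'=K^{1+c}\).
\end{enumerate}
\end{definition}

The flow in (L3) passes only \(o(1)\) through each hub. By (L2) and the triangle inequality, the pairs of ends of edges belonging to \(Z\) are \(CK^3\gamma_Z\)-light, and so are the pairs of feet of \(Z\) with adjacent bases.

Let \(0\le m\le\lambda\) be a function on \(V(Y)\setminus U\). Share each \(m(z)\) among the \(+\) hubs of \(Z\) in proportion to \(\mu_\alpha(z)\), and let \(a_\alpha\) be the total received by \(\alpha\). Then (L1) and (L2) give
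\begin{equation}\label{eq:share}
 0\le a_\alpha\le C\lambda/\gamma_Z,\qquad\fl{m-\textstyle\sum a_\alpha\mu_\alpha}\le CK^3\lambda.
\end{equation}

\subsection{Networks and supplies of terminals}
A \emph{network system} in a plan consists of a class \(Z_{\mathrm p}\) of density \(K^{-24A}\), a zone \(Z_0\) of density \(K^{-23A}\), and zones \(Z_1,\ldots,Z_\Delta\) of density \(K^{-22A}\). The hubs of \(Z_{\mathrm p}\) are attached to \(Z_0\), and those of \(Z_0\) to each of \(Z_1,\ldots,Z_\Delta\). In the next lemma, \(\pm\) is the side of the hub.

\begin{lemma}\label{lem:network}
There is a subgraph on these classes, called the \emph{network}, that contains \(Z_{\mathrm p}\), has no twin edges, and has the following property. If \(I\subseteq Z_{\mathrm p}\) and \(\fl{\sum_{\alpha\in I}\pm\mu_\alpha}\le K^{-23A-1}\), then some matching of the network misses exactly \(Z_{\mathrm p}\setminus I\).
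\end{lemma}
\begin{proof}
Partition the edges of the zone \(Z_0\) into \(\Delta\) matchings. The sum of \(\pm\mu_\alpha\) over the hubs missed by the \(i\)th matching is the sum of differences along all twin edges of \(Z_0\), minus the sum along this matching. Its flux is at most \(CK^{3-23A}\). By (L3) and the integrality of flows, the missed \(+\) hubs can be joined to the missed \(-\) hubs by disjoint paths through \(Z_i\). These paths have odd length. Treating them as edges makes \(Z_0\) a \(\Delta\)-regular bipartite multigraph. Add \(Z_{\mathrm p}\) and its edges to \(Z_0\).

Give each edge of the multigraph weight \(1/\Delta\), and give the edges at each \(\alpha\in I\) the weights \(\nu_\alpha^{Z_0}\). By (L3), changing the weights on the zone \(Z_0\) by \(o(1/\Delta)\) restores all its vertex sums to one. A bipartite graph with a fractional perfect matching has a perfect matching.
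\end{proof}

An absorber \emph{in a frame} lies in the union of its bodies and feet, and each of its terminals is the base of an unused foot. A set \(\cT\) of terminals \emph{dominates} a frame of degree \(K\) if every set \(S\) of its vertices satisfies
\[
 |S|\le K^{7A}\bigl(|\cT\cap S|+|\partial S|\bigr).
\]
Here \(\cT\cap S\) is the set of members of \(\cT\) in the bodies of vertices of \(S\). We identify a terminal with its foot.

\begin{lemma}\label{lem:supply}
If \(\cT\) dominates the child and \(0\le m\le K^{-20A}\) on \(V(Y)\setminus U\), there are weights \(a_\tau\in[0,1]\) on \(\cT\) with \(\fl{m-\sum a_\tau\mu_\tau}\le K^{-2A}\).
\end{lemma}
\begin{proof}
Use~\eqref{eq:share} to replace \(m\) by weights at most \(CK^{-17A}\) on the hubs of the child. By domination and the max-flow min-cut theorem, these can be routed to \(\cT\), with at most \(K^{-9A}\) on each edge and terminal. By (L2), this changes the measure by one of flux at most \(CK^{3-12A}\).
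\end{proof}

\section{Constructing layouts}\label{sec:layouts}
\subsection{Random links}\label{sec:links}
Let \(P\) be the lazy walk on \(Y\). A \emph{retraction} for \(U\subseteq V(Y)\) is a random map \(\psi:V(Y)\to V(Y)\setminus U\) that fixes \(V(Y)\setminus U\) and satisfies
\[
 \E|\psi^{-1}(z)|\le C,\qquad\E\,\cE(F\circ\psi)\le C\,\cE_{Y-U}(F).
\]
Here \(\cE_{Y-U}\) counts only the edges of \(Y-U\).

Suppose that \(U\) has a retraction. Let \(Z\) be a set of hubs, each with a sign. Each hub \(\alpha\) has a random \emph{approach}, a walk from \(\alpha\) whose last vertex has law \(\mu_\alpha\le CK^{-M}\) on \(V(Y)\setminus U\). All approaches of \(\alpha\) stay in a set of diameter at most \(K^{1/2}\). Assume that the sums \(m_\pm\) of the \(\mu_\alpha\) over the two signs satisfy \(m_\pm\asymp\gamma\ge K^{-30A}\) outside \(U\).

For \(z\notin U\), let \(J_\pm(z)\) be a random hub of the given sign, equal to \(\alpha\) with probability \(\mu_\alpha(z)/m_\pm(z)\). All these choices are independent. A \emph{random link} from a \(+\) hub \(\alpha\) follows its approach to \(z\) and takes one \(P\)-step to \(z'\). It is abandoned if \(z'\in U\). Otherwise it follows backwards an approach of \(\beta=J_-(z')\), conditioned to end at \(z'\), and is shortened to a path. Let \(w(\alpha,\beta)\) be the probability of reaching \(\beta\), and put \(\cE_w(f)=\sum w(\alpha,\beta)(f(\alpha)-f(\beta))^2\). All \(w\)-degrees are \(\asymp1\). The links that use a given approach have total weight at most \(C\) times its probability.

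For \(f:Z\to\mathbb R\), define the random function \(F=f\circ J_+\circ\psi\) on \(V(Y)\). If \(f\) is an indicator function, so is \(F\).

\begin{lemma}\label{lem:compare}
With \(z_\alpha\sim\mu_\alpha\), we have
\begin{equation}\label{eq:compare}
 \E\,\cE(F)\le\frac C\gamma\cE_w(f),\qquad\sum_\alpha\E(f(\alpha)-F(z_\alpha))^2\le C\cE_w(f),\qquad\E\|F\|_2^2\le\frac C\gamma\|f\|_2^2.
\end{equation}
If \(z\sim\mu\le CK^{-M}\) stays within distance \(K/2\) of \(\alpha\), then \(\E(f(\alpha)-F(z))^2\le C\cE_w(f)\). In particular, \((f(\alpha)-f(\beta))^2\le C\cE_w(f)\) whenever \(w(\alpha,\beta)>0\).
\end{lemma}
\begin{proof}
By definition,
\[
 \cE_w(f)=\sum_{z,z'\notin U}m_+(z)P(z,z')\,\E\bigl(f(J_+(z))-f(J_-(z'))\bigr)^2,
\]
and \(P(z,z)\ge1/2\). Comparing two \(+\) hubs through a \(-\) hub, and using the retraction, gives the first two bounds. The third follows from \(m_+\ge\gamma/C\). The remaining statements follow from~\eqref{eq:compare} and from~\eqref{eq:spread} applied to \(\cD(\mu_\alpha,\mu)(F)\).
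\end{proof}

To \emph{make \(Z\) a zone of degree \(D\)}, we use the links as items, with their probabilities multiplied by \(D\). The pair \(\{\alpha,\beta\}\) is one of the resources. We test the degrees and the energy; one link contributes at most \(C/D\) times the mean of each test. The selected graph then has degrees \(\asymp D\) and energy \(\cE_Z\asymp\cE_w\).

Suppose that further objects \(\tau\) have approaches with the same bounds. To \emph{attach them with degree \(D\ge K^b\)}, follow the approach of \(\tau\) to \(z\), and then a reversed approach of \(J_\pm(z)\). For a hub we use the opposite sign, and for a foot the sign \(+\). Again we multiply by \(D\), use the pair of ends as a resource, and test the degrees. The second half of such a link contains any given vertex with probability at most \(K^{-M/2}\), since \(\mu_\tau\le CK^{-M}\) and, in our applications, the approaches of \(Z\) have total load at most one at each vertex.

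Let the pairs \((\mu_\tau,\mu_\tau)\) with weights \(a_\tau\le1\) be \(\sigma\gamma\)-light. We impose the tests
\begin{equation}\label{eq:attach}
 \sum_\tau a_\tau\nu^Z_\tau\le C\sigma+K^{-b/2},\qquad
 \sum_\tau a_\tau\E(f(\beta_\tau)-F(z_\tau))^2\le(C\sigma+K^{-b/2})\cE_w(f),
\end{equation}
where \(\beta_\tau\sim\nu^Z_\tau\) and \(z_\tau\sim\mu_\tau\). Their means are at most \(C\sigma\) and \(C\sigma\cE_w\): compare \(f(\beta_\tau)\) first with the value of \(F\) at the middle of the link, and use~\eqref{eq:compare}. One link contributes at most \(C/D\) and \(C\cE_w/D\).

These tests have two consequences. First, take all \(a_\tau=1\). For a zone other than the child, (L2) gives \(\sigma\le CK^{4-A}\). Let \(|a'_\tau|\le1\) and \(\fl{\sum a'_\tau\mu_\tau}\le\gamma/K\). For \(f=1_S\), equations~\eqref{eq:compare} and~\eqref{eq:attach} give
\[
 \Bigl|\sum a'_\tau\nu^Z_\tau(S)\Bigr|\le2K^{-b/2}\cE_w(f)+\frac\gamma K\E\,\cE(F)=o(1)\cE_Z(1_S).
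\]
By the max-flow min-cut theorem, this proves (L3).

Second, suppose that the family in (L2) for the child is \(K'\Theta\gamma\)-light. Let \(a_\tau\) be the number of edges of the child carrying the foot \(\tau\), divided by \(C_0K'\). Then~\eqref{eq:compare} and~\eqref{eq:attach} show that the family in (F3) is \(CK'\Theta\)-light. The child also inherits (F4). Indeed, fix an outcome \(F\) satisfying~\eqref{eq:compare} up to a factor four, take \(h\) for \(F\) in \(Y\), and put \(h'(\alpha)=\E h(z_\alpha)\). The first bound in (F4) worsens by a factor \(C\), and the other two by at most \(CK^{3A+2}\). Both losses are absorbed when \(K\) is replaced by \(K^{1+c}\).

\subsection{Layouts in a frame}
We first isolate a step that is used again in Section~\ref{sec:absorbers}. Let \(\Gamma\) be a frame and \(\gamma^*=K^{-1/2}\). Consider weighted connected subsets of \(V(\Gamma)\), called \emph{candidates}, of size at most \(K^{11b}\) and load at most \(K^{-1/3}\). Each contains one or two signed hubs. The approach of a hub starts at a random vertex of it and takes one \(P_0\)-step, reaching a \emph{start measure}. It then takes \(t\) lazy steps, where \(t\) has a fixed law on \([K^{3\eps},3K^c]\). Assume that the weighted sum of the start measures is at most \(C\gamma^*\). Assume also that, for each sign, the weighted sum of the end distributions is at least \(\gamma^*/C\) everywhere.

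\begin{lemma}\label{lem:hubs}
We can select disjoint candidates, subject to any further fine or coarse tests, whose union \(U\) has a retraction. Each approach avoids \(U\) after its first vertex with probability \(1-o(1)\). After conditioning on this, the sum of the end distributions for each sign is within two per cent of its mean at every vertex outside \(U\).

Moreover, suppose that some of the hubs have \(\sum\mu_\alpha\ge\gamma\) outside \(U\), and that \(\cT\) meets each of their candidates. Then \(|S|\le CK\gamma^{-1}(|\cT\cap S|+|\partial S|)\) for all \(S\subseteq V(\Gamma)\).
\end{lemma}
\begin{proof}
Write \(n_u=\delta_uP_0\). We test the start measures, the end distributions, and
\[
 n_v(U)\le K^{-1/4}\quad(v\in V(\Gamma)),\qquad\sum_{u\in U}\cD(n_u,n_u)\le K^{-1/4}\cE.
\]
These tests are fine by~\eqref{eq:spread},~\eqref{eq:heat} and \(\sum_u\cD(n_u,n_u)\le C\cE\). An approach meets \(U\) with probability at most \(CK^{c-1/4}\). By reversibility, the mass lost at any \(z\notin U\) is at most \(CK^{c-1/4}\gamma^*\).

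Let \(\psi(u)\) be an independent uniform neighbour of \(u\) outside \(U\). For \(G=F\circ\psi\), the edges meeting \(U\) have expected energy at most \(C\,\E\sum_{u\in U}\cD(n_u,n_u)(G)=o(1)\E\,\cE(G)\). So \(\psi\) is a retraction.

If an approach of \(\alpha\) ends in \(S\), then its candidate meets \(\cT\cap S\), or its candidate spans an edge of \(\partial S\), or the approach crosses \(\partial S\). Each edge is crossed with total probability at most \(C\). Thus \(\gamma|S\setminus U|\le C(|\cT\cap S|+|\partial S|)\). Every vertex of \(U\) has a neighbour outside \(U\), so \(|S\cap U|\le|\partial S|+CK|S\setminus U|\).
\end{proof}

\begin{lemma}\label{lem:split}
In a frame of degree \(K\le r_*\), every plan has a layout. Its twin pairs are among the candidates selected in an application of Lemma~\ref{lem:hubs}.
\end{lemma}
\begin{proof}
Put \(k=\lceil K^{3\eps}\rceil\) and \(s=\lceil K^{10b}\rceil\). All approaches take \(k\) lazy steps. Every form below is supported within \(Ck\) steps of its item, so \(L\le K^{4\eps}\) in Lemma~\ref{lem:select}. By~\eqref{eq:spread} and~\eqref{eq:heat}, the density and lightness tests for end distributions are always fine.

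\emph{Choosing hubs.}
Give each edge \(uv\) weight \(\gamma^*/K\). From each of its ends, called the \emph{centres}, take \(s\) independent lazy walks of length \(k\), conditioned to end on their starting side. Shorten them to paths, called \emph{legs}, and call their last vertices \emph{leaves}. Keep the outcome only if the following hold.
\begin{enumerate}[label=(\alph*)]
\item The legs are nontrivial and, together with \(uv\), form a tree branching only at the centres.
\item No vertex is adjacent to two leaves, or lies in sets \(N(\tau)\) for feet at two different leaves.
\item Ignoring the centres and the edges at them, no vertex lies in sets \(N(\tau)\) for feet on three different legs, and no set \(N(\tau)\) meets three different legs.
\end{enumerate}
A step of a leg visits a given vertex other than its centre with probability at most \(C/K\). It uses a given edge not at its centre with probability at most \(C/K^2\). By (F3), at most \(K^{1+\eta+b}\) pairs of an edge and a foot \(\tau\) on it have a given vertex in \(N(\tau)\). With~\eqref{eq:heat}, a union bound shows that the failure probability is \(o(1)\). This remains true given the position of one leaf, since that leg can be generated backwards.

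Each centre with its legs is a hub, and its approach starts at a uniform leaf. The weighted start measures are thus \(1+o(1)\) times a multiple of the degrees on the relevant side. By (b), each start measure is at most \(C/(sK)\). Apply Lemma~\ref{lem:hubs}, adding the tests \(\nu_\tau(U)\le1/10\), which are coarse by (c).

We also test lightness. Pair the end distribution of each hub with \(\nu_\tau P_0P^k\), for every foot \(\tau\) on the twin edge, on a uniform leg, and on an approach continued by one step. Weight the pairs by their probabilities. Before selection, each edge traversed is uniformly distributed up to a constant factor. By (F3) and Cauchy--Schwarz along the walks, the family is \(\gamma^*\Theta\)-light, where \(\Theta=Ck^3K^\eta\). Note that \(C\Theta\le(K')^\eta\).

\emph{Choosing classes.}
The items are now pairs of a selected candidate and a class \(Z\), with weight \(\gamma_Z/\gamma^*\) and with the candidate as resource. We test the end distributions and lightness in each class. This gives (L1). In fact \(m_+\) and \(m_-\) are within four per cent of the same multiple of the degrees, so the zones will have degrees within a factor three of the prescribed value. We also impose
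\begin{gather}
 \sum_\alpha K^{1+2b}\Pr(\text{the approach of }\alpha\text{ visits }v)\le K^{-6b}\qquad(v\notin U),\label{eq:load}\\
 \sum_\tau\nu_\tau\le K^{-b/4},\qquad\sum_\tau\nu_\tau P_0\le K^{-5b},\label{eq:feet}
\end{gather}
where \(\tau\) runs over the feet on the legs and at the centres and leaves. The means are negligible. One candidate contributes at most \(CkK^{-8b}\) to~\eqref{eq:load}. By (F2), (b) and (c), it contributes at most \(CkK^{\eta-b/2}\) and \(CsK^{-1/2}\) to~\eqref{eq:feet}. So these tests are fine.

\emph{Choosing edges.}
In one selection, make the child a zone of degree \(K'\), make the other zones of degree \(K^{1/3}\), and attach hubs with degree \(K^{1/3}\). The interior vertices of a link are resources. Their loads are at most \(CK^{-6b}\) by~\eqref{eq:load}. We keep the lightness tests, now for the feet on the selected edges. Their means are bounded as before, because each half of a link is dominated by an approach, and the two ends can be compared through the middle step.

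An edge of \(\Gamma\) not at a leaf lies on links of total weight at most \(CK^{-1-6b}\). By (F3), we may therefore impose~\eqref{eq:feet} on the feet of these edges too. Finally we impose \emph{avoidance tests}. The selected links must cover at most a tenth of each \(N(\tau)\). Also, for every vertex \(x\) and zone \(Z\), a random link attaching \(x\) to \(Z\) must meet them, away from \(x\), with probability at most \(1/10\). We bound this probability by a sum over the selected links. The mean is at most \(CkK^{-6b}\) and each term is at most \(Ck^2/K\), so these tests are fine.

\emph{Attaching feet.}
Every foot \(\tau\) on a twin edge, leg or selected link has at least half of \(N(\tau)\) unused. Select about \(K^{b/8}\) of these vertices as private to \(\tau\); the loads are small by~\eqref{eq:feet}. The approach of \(\tau\) starts at a uniform private vertex and is conditioned to avoid \(U\). This defines \(\mu_\tau\). In this selection we keep the lightness tests and the second avoidance test. We also require the start measures of the feet to have sum at most \(K^{-4b}\). This gives (L2), and the stronger bound for the child used in Section~\ref{sec:links}.

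Now attach the feet with degree \(K^b\), conditioning their links to avoid all vertices used so far. This at most doubles the weights. Each hub receives weight at most \(K^{1+2b}\), so the loads are at most \(CkK^{-3b}\). For the child we also test (F2). Its means are negligible, and one link contributes at most \(CK^{-b}\) and \(C/K'\) to its two sums.

\emph{The model.}
Add the bodies along each link to the body of a hub at one of its ends. Add the bodies of private vertices to their feet. Each new edge corresponds to a path between centres in \(\Gamma\). Concatenate the paths of the model along it, and remove the segments traversed twice. Two paths from a centre of \(\Gamma\) separate at that centre or at a leaf, and these lie on the same side. Hence their images in \(B\) share an initial segment of even length. Lengths and diameters grow by a factor at most \(Ck\), which gives (F1). Properties (L3), (F3) and (F4) were derived in Section~\ref{sec:links}.
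\end{proof}

\subsection{The first layout}
A subgraph of \(B\) is \emph{\(r\)-convex} if it contains the geodesic between any two of its vertices at distance at most \(r\). If \(U\) is \(3t\)-convex, each boundary edge \(e\) leads to a full \emph{outer tree} of depth \(t\). These trees are disjoint from each other and from \(U\). Let \(\nu_e\) be uniform on the leaves of the tree at \(e\).

\begin{lemma}\label{lem:convex}
Let \(U\) be \(3t\)-convex, with every vertex within distance \(\rho\ge1\) of a boundary edge, where \(C\rho\le t<g/10\). Suppose that the \(2t\)-neighbourhood of \(U\) is \(d^{-Ct}\)-thin. Then \(U\) has a retraction, and
\begin{equation}\label{eq:convex}
 \sum_{u\in U}\sum_{e,e'}\cD(\nu_e,\nu_{e'})\le2^{-t}\cE_{B-U},
\end{equation}
where \(e,e'\) run over the boundary edges within distance \(\rho+1\) of \(u\).
\end{lemma}
\begin{proof}
Write \(f=h+(f-h)\) with \(h=\Pi_{\lambda_0}f\). Since \(\sum_e\nu_e\le3^{-t}\), the part \(f-h\) contributes at most \(d^{O(\rho)}3^{-t}\cE(f)\) to the left side. By Cauchy--Schwarz along paths, \(h\) contributes at most \(d^{O(t)}\) times its energy near \(U\). So the left side is at most \((2/5)^t\cE(f)\).

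For \(u\in U\), fix a nearest boundary edge \(e(u)\) and choose \(\psi(u)\sim\nu_{e(u)}\) independently. The mean squared difference between the root and a uniform leaf of an outer tree is at most \(C\) times the energy in that tree. Hence \(G=F\circ\psi\) satisfies \(\E\,\cE(G)\le C\cE_{B-U}(F)+C(2/5)^t\E\,\cE(G)\). Both assertions follow.
\end{proof}

Put \(r=\lceil\sqrt{\log K_0}\rceil\).

\begin{lemma}\label{lem:first}
For \(Y=B\) and \(K=K_0\), every plan has a layout. It lies in a subgraph \(H\), which embeds in \(X\) and has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(H\) is \(r\)-convex in \(X\), and its \(r\)-neighbourhood is \(K^{-b/2}\)-thin.
\item Apart from edges joining feet to their bases, \(H\) has maximum degree three. Its branch vertices lie in the hub trees and foot trees described below, at distance at least ten from each other and from the roots and leaves of those trees.
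\item The root of each hub has a designated \emph{entry edge} leaving \(H\). Let \(ww'\) be an edge of \(B\) with \(\dist(w,H)\ge3\). For every class and side, there is a path of length at most \(K\) that starts with \(ww'\) and ends along the entry edge into a root of that class and side. Only its last three vertices may be within distance two of \(H\), provided that \(ww'\) does not point towards a vertex of \(H\) within distance \(r/3\) of \(w\).
\end{enumerate}
\end{lemma}
\begin{proof}
We follow the proof of Lemma~\ref{lem:split}, with non-backtracking approaches.

\emph{Choosing hubs and classes.}
A \emph{hub tree} is a rooted tree that branches in two at depths \(20,40,\ldots\), and has between \(K^3\) and \(2K^3\) leaves, twenty steps after the last branching. A \emph{foot tree} is defined in the same way, with about \(K^{3b}\) leaves. Join the roots of two hub trees by a twin path of length \(21\), and attach a foot tree to every vertex. Designate a further edge at each leaf of the hub trees, and an entry edge at each root. This is possible because \(d\ge4\).

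Let \(R_1\) be the depth of a foot tree plus \(3r\). As \(b\) is small, \(d^{R_1}\le K^{1/1000}\). Apply Lemma~\ref{lem:targets} to the non-backtracking walk and to the \(R_1\)-neighbourhoods of all embeddings of this tree, equally weighted. Each designated edge, directed inwards, gives a marking. We have \(\rho,a,k=O(\log K)\). We may assume that \(\gamma^*=\gamma\ge K^{-A/2}\) and \(3^{-k}\le K^{-M}\). Let \(U\) be the full preimage in \(B\) of the union of the selected neighbourhoods. We impose thinness, so Lemma~\ref{lem:convex} gives a retraction.

The approach of a hub leaves by the designated edge at a uniform leaf, and takes \(k\) or \(k+1\) further steps with equal probability. It is conditioned to avoid the other selected neighbourhoods. By Lemma~\ref{lem:targets}(i), this event has probability \(1-o(1)\). Now reverse the walk from a vertex \(z\notin U\). At most one selected neighbourhood is not distant, and a first step away from it avoids it. So parts (ii) and (iii) of that lemma give \(m_\pm\asymp\gamma^*\), with constants depending only on \(d\). This determines \(C_0\). The same holds for approaches that leave by entry edges.

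The approach of a foot leaves from a uniform leaf of its tree. Averaged over all embeddings, all the walks involved have uniform edge marginals. So the lightness tests of Lemma~\ref{lem:split} hold with \(\Theta=(\log K)^C\). For a vertex on an approach, we use here the average over its possible foot trees. Select the classes as before, replacing the right side of~\eqref{eq:load} by \(K^{-1/2}\), now at all vertices. We test the densities of the entry approaches as well.

\emph{Choosing edges.}
An item is now a link with a uniformly random foot tree at each interior vertex. Its resources are the vertices within distance \(R_1\) of the link. Thus \(\ell\le K^{1/500}\), the loads are at most \(K^{-1/3}\), and the tests of Section~\ref{sec:links} are fine. In this selection and the preceding one, we require the approaches of all feet to visit each vertex with total probability at most \(K^{-2b}\). This test is coarse. Indeed, the feet of one item have disjoint forward cones, so the item contributes at most \(CK^{-3b}\).

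The avoidance tests take the following form. Consider a random link from any directed edge \(e\) to any class and side, ending with an ordinary approach or an entry approach. Let \(t\in\{2,r\}\). For an item \(I\), take the probability that the second half of the link comes within distance \(t\) of \(I\). If \(\dist(e,I)\ge t+r/4\), add the same probability for the first half. We require the sum over the selected items to be at most \(1/10\). The \(t\)-neighbourhood of \(I\) is a subtree, so the first half can enter it at only one place. Each term is therefore at most \(C3^{-r/4}\). The mean is at most \(K^{-1/4}\), so the test is coarse.

\emph{Attaching feet.}
A link from a foot moves away from the hub or link that carries the foot. All other selected objects are at distance at least \(2r\) from its start. Condition it to meet its second half outside \(U\), and to stay at distance more than \(r\) from these other objects, except for the twin pair that it joins. By the avoidance tests and Lemma~\ref{lem:targets}(i), this event has probability at least \(1/2\). The one neighbourhood that may not be distant is handled by the bound \(C3^{-r/4}\).

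Take as resources the vertices within distance \(r\) of the link. Since \(d^r=K^{o(1)}\), we have \(\ell=K^{o(1)}\) and loads at most \(K^{-b+o(1)}\). The selection proceeds as in Lemma~\ref{lem:split}, including (F2). We impose the avoidance tests here too, and thinness in every selection.

Let \(H\) be the union of the hubs in the classes, their twin paths, the links and the feet. Any two of these subtrees either touch or are more than \(r\) apart, which gives (i). Property (ii) is clear. For (iii), first walk from \(ww'\) away from \(H\) until the distance is at least \(r/3-1\). Then take a random link that ends with a reversed entry approach. By the avoidance tests for \(t=2\) and Lemma~\ref{lem:targets}(i), it is as required with positive probability.
\end{proof}

\section{Absorbers in frames}\label{sec:absorbers}
\begin{theorem}\label{thm:absorber}
Every frame of degree \(K\), with \(K_0\le K\le r_*^{1+c}\), contains an absorber with two disjoint dominating sets of terminals.
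\end{theorem}

We first treat \(K\ge r_*\), and then use downward induction.

\subsection{The scale of polynomial growth}
\begin{proof}[Proof of Theorem~\ref{thm:absorber} for \(K\ge r_*\)]
By the definition of \(r_*\), at most \(K^C\) vertices of the frame lie within \(K^{1/2}\) steps of any vertex. Put
\[
 T=\lceil K^c\rceil,\qquad n_0=\lceil K^{b/100}\rceil,\qquad\kappa=(\log K)^{-2},\qquad p_u=\frac1T\sum_{T<t\le2T}\delta_uP^t.
\]
Call an edge \(uv\), with \(u\) on the side \(+\), \emph{good} if \(\|p_u-p_v\|_1\le\kappa\) and, for every foot \(\tau\) on \(P_{uv}\), at least half of the \(x\in N(\tau)\) have \(\|p_u-p_x\|_1\le\kappa\).

\emph{Most edges are good.}
Fix \(z\) and put \(m(u)=p_z(u)/\deg u\). Give \(uv\) mass \(m(u)+m(v)\), so the total mass is one. We claim that, with \(\delta=C\sqrt{\log K/T}\),
\begin{equation}\label{eq:entropy}
 \sum_{uv}|m(u)-m(v)|\le\delta,\qquad\sum_{uv}(m(u)+m(v))\|p_u-p_v\|_1\le\delta.
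\end{equation}
Let \((x_t)\) be the lazy walk from \(z\). The relative entropy of \(P^t(z,u)P(u,v)\) with respect to \(P^{t+1}(z,v)P(v,u)\) is the increment of \(\operatorname{Ent}(x_t)+\E\log\deg x_t\). These increments sum to at most \(C\log K\), so Pinsker's inequality gives the first bound.

For the second, the mutual information of \(x_{t+1}\) and \(x_{t+t'}\) given \(x_t\) equals
\[
 \operatorname{Ent}(x_{t+t'}\mid x_t)-\operatorname{Ent}(x_{t+t'}\mid x_{t+1}).
\]
This telescopes when \(t+t'\) is fixed, so its average over \(T<t,t'\le2T\) is at most \(C\log K/T\). Apply Pinsker's inequality again. In both cases, shifting the time by one costs \(O(1/T)\).

The vectors \(\xi(u)=(\sqrt{m(u)p_u(y)})_y\) satisfy \(\sum_{uv}\|\xi(u)-\xi(v)\|_2^2\le2\delta\). If \(\|p_u-p_x\|_1>\kappa\), then \(\|\xi(u)-\xi(x)\|_2^2\ge m(u)\kappa^2/16\). Apply (F3) to each coordinate of \(\xi\). It follows that the edges that are not good have mass at most \(CK^\eta\delta/\kappa^2=o(1)\).

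\emph{Packing cycles.}
A \emph{bundle} is a set of \(2n_0\) vertex-disjoint cycles of bounded length, lying in a ball of radius \(C\log K\) of the graph of good edges. Every graph of good edges with minimum degree at least \(K^{1/2}\) contains a bundle. Indeed, the volume bound gives such a ball with average degree at least \(K^{1/2}/2\). The Moore bound then gives a cycle of bounded length in it, even after deleting \(Cn_0\) vertices.

Take a maximal family of edge-disjoint bundles. The remaining good edges can be oriented with out-degree at most \(K^{1/2}\), so they have mass \(o(1)\) by~\eqref{eq:entropy}. Thus, for every \(z\), the bundles cover edges of mass \(1-o(1)\).

\emph{Small absorbers.}
Choose \(n_0\) cycles of a bundle at random, and \(2n_0+2\) distinct random \emph{end vertices} on the others. Each chosen cycle gives an even cycle in the model, with a foot at every vertex. We join pairs of feet to turn these cycles into switches and to chain the switches together. We then join the remaining \(2n_0+2\) feet to the end vertices. The result is an absorber whose terminals are the roots of the end vertices.

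To find these paths, represent an end vertex by itself. Represent a foot \(\tau\) by a uniform vertex of \(N(\tau)\) satisfying the inequality in the definition of a good edge. Any two representatives \(x,x'\) have \(\|p_x-p_{x'}\|_1=o(1)\). Choose \(y\) proportionally to \(\min(p_x,p_{x'})\), and take walks from \(x\) and \(x'\) conditioned to end at \(y\). Each has law at most twice that of an unconditioned walk. There are at most \(Cn_0K^\eta\) walks. Each visits any given vertex, other than its own end vertex, with probability at most \(CTK^{-b/2}\). With probability \(1-o(1)\), different paths are disjoint and meet the bundle only at their own end vertices. We condition on this.

\emph{Joining them.}
Give each bundle weight \(\gamma^*n_0/K\) for each sign, and regard these absorbers as candidates with one hub. An approach starts at a uniform end vertex, and its number of lazy steps is uniform in \((T,2T]\). By (F3), the loads are at most \(C\gamma^*n_0TK^\eta\). The weight with which approaches start at \(v\) is comparable to \(\gamma^*\) times the proportion of edges at \(v\) covered by bundles. By reversibility and \(\|p_zP_0-p_z\|_1=O(1/T)\), the weighted sum of the end distributions is \(\asymp\gamma^*\) at every \(z\). So Lemma~\ref{lem:hubs} applies.

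Make the selected hubs a zone of degree \(\sqrt{n_0}\), with all vertices of a link as resources, including its ends. The loads are at most \(C/\sqrt{n_0}\) and \(\ell\le CT\), so Lemma~\ref{lem:select} applies because \(c\) is small in terms of \(b\). The frame is connected by (F4), and hence so is the zone, by~\eqref{eq:compare}. The links of a spanning tree join the small absorbers into one. At least two terminals of each remain, and Lemma~\ref{lem:hubs} shows that they form two dominating sets.
\end{proof}

\subsection{The induction step}
\begin{proof}[Proof of Theorem~\ref{thm:absorber} for \(K<r_*\)]
\emph{The plan.}
Put \(q=\lceil K^{18A}\rceil\). Besides the child, take the following classes:
\begin{itemize}
\item \(q\) network systems;
\item zones \(L_1,\ldots,L_{q-1}\) of density \(K^{-20A}\), and zones \(L_0,L_q\) of density \(K^{-A}\);
\item \emph{relay} classes \(Y_1,\ldots,Y_q\) of density \(K^{-21A}\).
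\end{itemize}
Attach the hubs of \(Y_j\) and the feet of the \(j\)th system to \(L_{j-1}\) and \(L_j\). Attach the feet of the child to \(L_0\) and \(L_q\). Lemma~\ref{lem:split} gives a layout. By induction, the child contains an absorber \(\cA'\) with disjoint dominating sets \(\cT_1,\cT_2\).

Add the twin edges of \(Z_{\mathrm p}\) to the \(j\)th network, and let \(N_j\) be the union of the paths of its model. In the middle of each of these twin paths, choose an edge that lies in the lifted matching exactly when the twin edge is matched. Call it a \emph{port}. Any union of twin pairs satisfies the hypothesis of Lemma~\ref{lem:network}, by (L2). Hence \(N_j\) has a perfect matching containing any prescribed set of ports and no other port.

\emph{The forced paths.}
Let \(A_j^\pm\) be the set of feet of the vertices of \(N_j\) on the side \(\pm\), excluding the ends of ports. Let \(a_j^\pm\) be the sum of their measures. Take \(\lambda=K^{-21A}/C\) with \(C\) large. By (L2), applied along a perfect matching containing all ports, \(a_j^\pm\le\lambda\) and \(\fl{a_j^+-a_j^-}\le K^{4-22A}\).

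We construct a flow through \(L_0,\ldots,L_q\). Each foot in \(A_j^+\) takes one unit from \(L_{j-1}\), and each foot in \(A_j^-\) sends one unit into \(L_j\). The hubs of \(Y_j\) pass flow from \(L_{j-1}\) to \(L_j\), with the weights given by~\eqref{eq:share} for \(m=\lambda-a_j^+\). The terminals in \(\cT_1\) send flow into \(L_0\), and those in \(\cT_2\) take flow from \(L_q\). Their weights are given by Lemma~\ref{lem:supply} for \(m=\lambda\). All these weights are at most one.

Up to an error of flux at most \(\gamma_{L_j}/(2K)\), the measures entering and leaving \(L_j\) both equal \(\lambda\). So (L3) completes the flow, with at most one unit through every hub. By integrality there are disjoint paths such that
\begin{itemize}
\item each foot of each \(A_j^\pm\) is an end of exactly one path;
\item each path leads from \(\cT_1\) or some \(A_i^-\), to \(\cT_2\) or some \(A_j^+\), with \(i<j\) if both occur.
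\end{itemize}
Realize them as forced paths through the feet and bodies. Let \(\cA\) consist of \(\cA'\), the \(N_j\) and these paths. A state is given by a state of \(\cA'\) and a perfect matching of each \(N_j\). The terminals are the ends of ports and the unused terminals of \(\cA'\).

\emph{The absorbing property.}
Take any pairing of the terminals. Together with the ports, it forms cycles, and paths ending at terminals of \(\cA'\). Choose one port in each cycle, and take perfect matchings that omit exactly the chosen ports. No two ports are adjacent. So each opened cycle becomes part of a connection between a \(+\) vertex and a \(-\) vertex of a single \(N_j\), neither on a port. Every other matching edge that is not a port also joins two such vertices.

Since the forced paths increase the index \(j\), no cycle is formed. Everything outside \(\cA'\) therefore lies on paths that pair the terminals of \(\cA'\). A suitable state of \(\cA'\) closes them into one cycle.

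The classes \(Z_{\mathrm p}\) have total density at least \(K^{-6A}\). By (L1) and Lemma~\ref{lem:hubs}, the \(+\) ends and the \(-\) ends of the ports form two dominating sets.
\end{proof}

\section{Proof of the main theorem}\label{sec:assembly}
From now on \(K=K_0\), and all sizes are bounded independently of \(g\). Apply Lemma~\ref{lem:first} to a plan consisting of the child, one network system, and a zone of density \(K^{-A}\). Attach the feet of the child and of the system to this zone. Theorem~\ref{thm:absorber} gives an absorber \(\cA\) in the child. Let \(N\) be the union of the paths of the network. By (L2), Lemma~\ref{lem:supply}, (L3) and integrality, disjoint forced paths join all vertices of \(N\), through their feet, to terminals of \(\cA\). Let \(W\subseteq H\) be the union of \(\cA\), \(N\) and these paths.

Call the roots of the hubs of \(Z_{\mathrm p}\) the \emph{entries}. Fix a state of \(\cA\), and a matching of \(N\) that misses exactly the entries.

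\subsection{An initial 2-factor}
Put \(X'=X-V(H)\), and let \(B'\) be its preimage in \(B\).

\begin{lemma}\label{lem:factor}
There is a 2-factor \(F\) of \(X\) containing the fixed state, matching and forced paths, and the entry edges of all entries. Every path of \(F\) in \(H-V(W)\) has at most ten edges. There is also \(x:E(X')\to[\frac1{2d},1-\frac1{2d}]\) with the same vertex sums as \(F\cap E(X')\).
\end{lemma}
\begin{proof}
\emph{Edges at \(H\).}
In our constructions, each body or foot of the first layout is used by at most one network, switch cycle or forced path. A foot is used only together with its base. After shortcutting the forced paths, \(W\) therefore meets each hub tree and each foot tree in a connected set. So every unused branch vertex has an unused neighbour in its tree. Add an edge to such a neighbour. Add the edge to the foot at every unused base and every unused terminal, and add the entry edge at every entry.

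By Lemma~\ref{lem:first}(ii), no vertex now has degree above two, and the paths formed outside \(W\) are short. A vertex of degree \(i\) in \(H\) has at least \(i-2\) chosen edges. As \(d\ge4\), we can complete its degree to two with edges leaving \(H\). Set \(x=1\) on the chosen edges, and \(x=0\) on the other edges meeting \(H\).

\emph{A fractional solution.}
Lemma~\ref{lem:convex} applies to the preimage of \(H\), with \(\rho=2\) and \(t=\lfloor r/3\rfloor\). Start with \(x=2/d\) on \(X'\). For each boundary edge \(e\), add \((x_e-2/d)(1-d)^{-j}\) to the edges at depth \(j\le t\) of its outer tree. All values on \(X'\) now lie in \([1/(d-1),2/3]\), and the vertex sums equal two except at the leaves of the outer trees.

Lift to \(B\), and sign the errors by the sides. The error in a set \(S\) is then a sum, over the edges meeting the preimage of \(H\), of terms \(\pm(x-2/d)(\nu_e(S)-\nu_{e'}(S))\). Here an end \(u\) in the preimage of \(H\) is represented by \(e(u)\), and the outer end of a boundary edge by that edge. By~\eqref{eq:convex}, the error is at most \(C2^{-t}|\partial_{B'}S|\). So a flow of size at most \(1/(4d)\) on each edge corrects it. Averaging over the lifts of each edge gives \(x\) with all vertex sums two and values in the stated range.

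\emph{An integral solution.}
Let \(f(v)\) be the sum of \(x\) over the edges of \(X'\) at \(v\). These are integers with even total. By Edmonds's description of the \(f\)-factor polytope~\cite[Chapter~33]{Schrijver}, an \(f\)-factor exists if
\[
 \sum_{e\in\partial S}|x_e-y_e|\ge1
\]
for all \(S\subseteq V(X')\) and \(y\in\{0,1\}^{\partial S}\) with \(\sum y_e\not\equiv f(S)\pmod2\). The retraction shows that \(X'\) is connected, so we may assume that both sides of the cut are connected. The inequality is clear if \(|\partial S|\ge2d\). It also holds if one side induces a tree, since the degree equations on a tree define an integral polytope.

In the remaining case both sides have at least \(g\) vertices and \(|\partial S|<2d\). The retraction extends the lift of \(1_S\) to a function of energy at most \(C\). By Lemma~\ref{lem:spectral}, this function is within \(1/4\) of its projection under \(\Pi_{\lambda_0}\) at all but \(C\) vertices. As \(g\to\infty\), the projection is nearly constant on each ball of bounded radius. But a suitable ball around a cut edge contains more than \(C\) vertices of each side, a contradiction.
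\end{proof}

\subsection{Moving defects to the entries}
In \(B'\), direct the edges of \(F\) from \(-\) to \(+\), and the other edges from \(+\) to \(-\). Directed paths alternate between edges in and out of \(F\). The values \(|x-1_F|\) form a circulation, so a proportion at least \(1/(2d+1)\) of each cut points in each direction. A \emph{sink} is a vertex joined by an entry edge to a \(+\) entry. By Lemma~\ref{lem:first}(iii), every vertex of \(B'\) is within distance \(R=K+3\) of a sink in \(B'\).

Hence, for some \(c_0>0\), every set \(S\) has at least \(c_0|S|\) sinks and outgoing edges in total. There is thus a flow with unit capacities in which every vertex sends \(c_0\) to the sinks. Let \(Q\) be the Markov chain that follows this flow and is killed when the flow is absorbed. Let \(\phi(v)\in[c_0,d+1]\) be the total outflow at \(v\). Then \(\phi Q=\phi-c_0\), and so
\begin{equation}\label{eq:decay}
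 \sum_uQ^j(u,v)\le C_2\theta^j
\end{equation}
for constants \(C_2\) and \(\theta<1\). Reversing the directions and using the \(-\) entries gives a second, backward chain with its own sinks.

Let \(w^-w\) be an edge of \(F\), traversed in either direction, with \(\dist(w,H)\ge3\). Use Lemma~\ref{lem:first}(iii) to fix a \emph{route} from \(w\) to an entry, avoiding \(w^-\). To \emph{activate} the route, add its edges to \(F\). Then remove the other edges of \(F\) at its vertices outside \(H\), keeping \(w^-w\). Each added edge, with one removed edge at each end, forms a directed path of length three. Its two ends have lost an edge. We call them \emph{sources}, one for each chain.

Choose a constant \(\rho_1\ge K\) with \(R3^{-\rho_1}\le K^{-24A}\), and then a sufficiently large \(\rho\). The \emph{tree of a source} is the union of all its trajectories of length at most \(\rho/3\). We apply Lemma~\ref{lem:targets} to the following trees, each of weight \(\gamma\).
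\begin{itemize}
\item A \emph{starter} consists of \(w^-w\), the route, the removed edges and the trees of their sources.
\item A \emph{station} is the tree of an arbitrary vertex, regarded as a source of one chain, and marked at that vertex.
\end{itemize}
By convexity and Lemma~\ref{lem:factor}, most vertices of a long path of \(F\) avoiding \(W\) are at distance at least three from \(H\). Put \(L=\lceil\gamma^{-3}\rceil\). With fine tests we ensure that every such path of length \(L\), in each direction, contains the edge \(w^-w\) of a selected starter.

Next we give each selected source its \emph{continuations}. If its tree contains a sink, it has one continuation, a trajectory to that sink. Otherwise run the chain for \(k\) steps. If it is absorbed with probability at least \(1/2\), condition it on being absorbed without meeting another selected tree. If not, condition it on the event in Lemma~\ref{lem:targets}(iii). A trajectory that ends at the mark of a station meets that station only there, since the edges of the station point away from its mark.

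Use these trajectories as items, of total weight \(\rho^{200}\) for each source. Their resources are their vertices from time \(\rho/4\) onwards. By~\eqref{eq:decay} and Lemma~\ref{lem:targets}(ii), the loads are
\[
 O\bigl(\rho^{200}(\theta^{\rho/4}+\theta^{k/2}/\gamma)\bigr).
\]
Lemma~\ref{lem:select} therefore gives each of these sources two continuations. Continuations of different sources are edge-disjoint, and at most one ends at any station or sink. In both selections we impose thinness, so that the \(\rho_1\)-neighbourhood of everything selected is \(\rho^{-3}\)-thin.

Now activate any set of selected starters, and let every source pick one of its continuations. From each source of an active starter, follow the picked continuations from station to station. No station is reached twice, so we arrive at a sink. Exchange edges along these paths, and remove the entry edges at their ends. Every vertex then has degree two, except for a set \(I\) of entries.

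\begin{lemma}\label{lem:close}
Changing the matching of \(N\) completes the resulting graph to a 2-factor.
\end{lemma}
\begin{proof}
The modified edges form paths from \(-\) entries to \(+\) entries, each passing through one starter and some stations. Give an entry the measure \(\mu_\alpha\) of its hub. Give a starter or station the uniform measure on a ball of radius \(\rho_1\) about one of its vertices. Then \(\sum_{\alpha\in I}\pm\mu_\alpha\) is the sum of the differences of consecutive measures along these paths.

A station lies on at most one path, and a starter on at most \(R\). So the measures have sum at most \(CK^{-24A}\). Split \(f\) into \(h=\Pi_{\lambda_0}f\) and \(f-h\). The second part contributes at most \(CK^{-24A}\cE(f)\) to the sum of the forms \(\cD\) of consecutive pairs. Consecutive measures lie within distance \(O(\rho^2)\), so by thinness \(h\) contributes \(O(\rho^{-1})\cE(f)\). For large \(\rho\), the flux is at most \(CK^{-24A}\), and Lemma~\ref{lem:network} applies.
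\end{proof}

\subsection{Completing the proof}
We use the local lemma in the following form~\cite[Corollary~6.1.10]{Zhao}. If each of finitely many events has probability less than \(1/2\), and the probabilities of its neighbours in a dependency graph sum to at most \(1/4\), then some outcome avoids all the events.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Activate each selected starter with probability \(p=1/(100L)\), and let each source pick a continuation uniformly. Make all these choices independently. Let \(F'\) be the 2-factor given by Lemma~\ref{lem:close}. We show that, with positive probability, \(F'\) has no long path avoiding \(W\).

\emph{Localizing.}
Each continuation has a unique sequence of predecessors. Choose a constant \(j\) much larger than \(L\). Call a continuation \emph{doubtful} if it has at least \(j\) predecessors, and it and its last \(j\) predecessors are all picked. This has probability at most \(2^{-j}\). Whether a continuation that is not doubtful is used depends only on variables at bounded distance. It is used and not doubtful with probability at most \(p\).

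Call a path avoiding \(W\) \emph{possible} if it lies in a graph obtained from \(F\) by applying the active starters, the used continuations that are not doubtful, and any set of doubtful ones. Every path of \(F'\) avoiding \(W\) is possible.

Let \(\mathcal S\) consist of the edges of the selected routes, their removed edges and the continuations. In any of these graphs, edges alternate along continuations, except at a source or where its two continuations separate. So a possible path has at most \(R+10\) consecutive edges in \(\mathcal S\). The variables relevant to a vertex are attached to objects at bounded distance from it in \(\mathcal S\). Since \(g\) is large, the parts of a path of bounded length on the two sides of an edge outside \(\mathcal S\) depend on disjoint sets of variables.

\emph{Counting paths.}
A \emph{block} starts with a directed edge of \(F\) outside \(\mathcal S\), takes \(2L\) steps, and stops at the next edge outside \(\mathcal S\). A possible block has length at most \(3L\). We bound the expected number of possible blocks from a given edge.

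If no continuation within distance \(3L\) is doubtful, there is at most one such block. Within \(L\) steps, the path of \(F\) from the given edge reaches \(W\) or the edge \(w^-w\) of a selected starter. With probability at least \(1/2\), nothing that it meets earlier is active, used or doubtful. Independently, the starter is active with probability \(p\), and the path then follows its route into \(W\). The expected number of possible blocks is therefore at most
\[
 1-p/2+d^{7L}2^{-j}\le1-p/4.
\]

For a large constant \(T\), consider the events that a path of length \(8LT\) is possible. Split such a path at any of its vertices; one part contains \(T\) consecutive blocks. By independence, the events for paths through a given vertex have total probability \(O(T(1-p/4)^T)\). Each vertex has boundedly many relevant variables, and each variable is relevant to boundedly many vertices. So the neighbours of any event have total probability \(O(T^2(1-p/4)^T)\), which is at most \(1/4\) for large \(T\). By the local lemma, some outcome has no possible path of length \(8LT\).

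\emph{Absorbing.}
Since \(g>8LT\), every cycle of \(F'\) meets \(W\). The forced paths then ensure that every cycle meets \(\cA\). Thus the edges of \(F'\) outside the fixed state form paths that pair the terminals of \(\cA\) and cover all vertices outside \(\cA\). Replacing that state by one suited to this pairing gives a Hamiltonian cycle of \(X\).
\end{proof}

\end{document}
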